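\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Comb}{Comb}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[Rational points on 2-Fano varieties]{Rational points on 2-Fano varieties over function fields of surfaces}
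\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth Fano variety of geometric Picard number one over the function field of a complex surface. Suppose that the lines through a general point form a nonempty irreducible variety. We show that if $X$ has positive second Chern character, or more generally contains one very twisting scroll, then a Brauer class is the only obstruction to a rational point. When this class vanishes, weak approximation holds at the divisorial places. Nothing is assumed about the degenerate fibers. Along the way we prove that these varieties are rationally simply connected.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All fields have characteristic zero, apart from the residue fields in Corollary \ref{global}. Let $X$ be a smooth, projective, geometrically integral variety of dimension at least two over a field $K$. Let $L$ be an ample line bundle on $\overline X=X_{\overline K}$. A \emph{line} is a map $\PP^1\to\overline X$ of $L$-degree one, up to reparametrization. Let $F$ be the space of free lines, with universal family
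\[
\pi:U\to F,\qquad \ev:U\to \overline X .
\]
Both morphisms are smooth. All lines through a general point $x$ are free, so $H_x=\ev^{-1}(x)$ is smooth and projective.

\medskip
\noindent\textbf{Conditions.} We consider three conditions on $\overline X$.
\begin{itemize}
\item[(L)] $\Pic(\overline X)=\mathbb Z L$, and $H_x$ is nonempty and irreducible for general $x$.
\item[(F)] $\overline X$ is \emph{2-Fano}: it is Fano, and $\ch_2(T_{\overline X})$ has positive degree on every surface in $\overline X$.
\item[(T)] $\overline X$ has a \emph{very twisting scroll}: a map $\zeta:\PP^1\to U$ such that $\zeta^*\ev^*T_{\overline X}$ and $\zeta^*T_\pi$ are nef and $\zeta^*T_{\ev}$ is ample.
\end{itemize}
Under (L), the obstruction to defining $L$ over $K$ is a class in $\mathrm{Br}(K)$. It vanishes if $X(K)\neq\emptyset$.

\medskip
Graber, Harris and Starr \cite{GHS} proved that a rationally connected variety over the function field of a complex curve has a rational point. For the function field of a surface, de Jong and Starr proposed the principle that a Brauer class should be the only obstruction to a point on a rationally \emph{simply} connected variety \cite{dJS06,dJHS}. They introduced 2-Fano manifolds \cite{dJS07} as a numerical counterpart of this notion. A smooth complete intersection of type $(d_1,\dots,d_c)$ in $\PP^n$ is 2-Fano exactly in the Tsen--Lang range $\sum d_i^2\le n$. In general, 2-Fano manifolds are conjectured to be rationally simply connected, see \cite{ABC}.

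The closest earlier result is that of de Jong, He and Starr \cite[Corollary 1.1]{dJHS}. They find a rational section of a family over a surface under the following hypotheses.
\begin{enumerate}
\item The geometric generic fiber has a very twisting scroll, a notion going back to \cite{HS}.
\item The variety $H_x$ and the space of long chains of free lines joining two general points are rationally connected. This implies (L).
\item The total space is smooth. Away from finitely many points of the surface, the fibers are irreducible and $L$ extends to a relatively ample line bundle.
\end{enumerate}
They expected the irreducibility in (3) to be superfluous. Hypothesis (3) can be avoided for homogeneous spaces \cite{dJHS,Zhu}, and when the fibers have a parameter space with boundary of codimension two \cite{SX}. Hypotheses (1) and (2) and their variants have been checked class by class, for instance in \cite{dJS06,DeL,Min}. For complete intersections, Pan \cite{Pan} describes the space of conics through two general points as a complete intersection. For abstract 2-Fano manifolds, Araujo and Castravet \cite{AC} showed that $H_x$ is Fano.

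We remove (3), replace (2) by (L), and derive (1) from the 2-Fano condition. Our main theorem is the following.

\begin{thm}\label{main}
Let $K$ be the function field of a complex surface. Suppose that $X$ satisfies {\rm(L)} and one of {\rm(F)} and {\rm(T)}.
\begin{enumerate}
\item $X(K)\ne\emptyset$ if and only if $L$ is defined over $K$.
\item In that case $X(K)$ is dense in $\prod_v X(K_v)$, where $v$ runs through any finite set of divisorial valuations of $K$. In particular $X(K)$ is Zariski dense.
\end{enumerate}
\end{thm}

Strict positivity in (F) is needed. For $d\geq 3$, the hypersurface $\sum_{0\le i,j<d}s^it^jx_{ij}^d=0$ over $\C(s,t)$ satisfies (L), has $\ch_2=0$, and has no rational point.

We do not know whether every 2-Fano manifold satisfies (L), and we prove nothing without it. It is automatic when $-K_{\overline X}=iL$ with $L$ very ample and $2i\ge\dim X+3$. Indeed, the Picard number is then one \cite{Wis}, and $H_x$ is a smooth subvariety of $\PP(T_x\overline X)$ of at least half its dimension.

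The existence of points comes from a statement over an arbitrary constant field.

\begin{thm}\label{anyfield}
Let $K=k(B)$, where $B$ is a smooth projective geometrically connected curve over a field $k$. Suppose that $X$ satisfies {\rm(L)} and one of {\rm(F)} and {\rm(T)}, and that $L$ is defined over $K$. Then there is a rationally connected $k$-variety $V$ such that $X(K(V))\neq\emptyset$.
\end{thm}

The geometric input proves the conjectured rational simple connectedness of 2-Fano manifolds under (L).

\begin{thm}\label{geometry}
Let $X$ be a variety over an algebraically closed field satisfying {\rm(L)}.
\begin{enumerate}
\item If {\rm(T)} holds, then $H_x$ is rationally connected for general $x$. So is the space of chains of $n$ free lines joining two general points, for all $n\gg0$.
\item {\rm(F)} implies {\rm(T)}.
\end{enumerate}
\end{thm}

There is also an application to global function fields. The specialization argument of Starr and Xu \cite{SX} now works with no condition on the degenerate fibers.

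\begin{cor}\label{global}
Let $k$ be a $p$-adic field with residue field $\mathbb F$. Let $\mathcal B$ be a smooth projective curve with geometrically connected fibers over its ring of integers. Let $\X\to\mathcal B$ be a projective morphism whose generic fiber satisfies the hypotheses of Theorem \ref{anyfield}. Then $\X_{\mathbb F}\to\mathcal B_{\mathbb F}$ has a section.
\end{cor}

Theorem \ref{main} is proved in the last section. We outline the argument. In Section 3 we show that a twisting scroll lets us transport the rational quotient of the space of chains along lines, and that this forces the quotient to be a point. In Section 4 we construct a twisting scroll from a bound on the slopes of the tangent bundle of $H_x$.

Sections 5 and 6 show that the Abel map on a suitable space of sections has rationally connected general fibers. The division into a stable statement and a twisting argument is that of \cite{dJHS}. What is new is a model at the bad places on which nearby points are joined by integral chains of lines. These two sections use weak approximation for rationally connected varieties over function fields of \emph{curves}, which we quote from the recent preprint \cite{Wu}. Theorem \ref{geometry} does not depend on it.

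This yields rational points when local points exist at the bad places. In Section 7 we create the local points by passing to $K(z)$ and changing the field of constants.

We fix the following notation.
\begin{itemize}
\item A variety is \emph{rationally connected} if it is geometrically integral and a smooth projective model of it is geometrically rationally connected.
\item $U_2=U\times_FU$ is the space of \emph{links}, that is, of free lines with two marked points, which may coincide.
\item $C_n=U_2\times_X\dots\times_XU_2$ is the space of chains $(x_0,\ell_1,x_1,\dots,\ell_n,x_n)$. The fiber of $e_n=(x_0,x_n):C_n\to X\times X$ over $(p,q)$ is $P_n(p,q)$.
\item $\Delta_i\subset C_n$ is the divisor where the two marked points of $\ell_i$ coincide.
\item $d=\dim H_x$.
\end{itemize}

\section{Preliminaries}

By the Lefschetz principle, the geometric results that we quote or prove over $\C$ hold over every algebraically closed field. We freely use the deformation theory of free curves and sections \cite[II.3, II.7]{K}. In particular, a tree of free rational curves can be smoothed. A general deformation of a free curve or section avoids a given subset of codimension two and is transversal to a given divisor.

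\begin{thm}\label{known}
Let $\Omega$ be an algebraically closed field and $B$ a smooth projective curve over $\Omega$.
\begin{enumerate}
\item {\rm(\cite{GHS}, \cite[\S7]{CT})} A smooth projective rationally connected variety over $\Omega(B)$ or $\Omega((t))$ has a rational point.
\item {\rm(\cite{HX})} Let $W\to W'$ be a projective morphism of smooth varieties over any field, with rationally connected generic fiber. The fiber over any point $w$ contains a rationally connected subvariety defined over the residue field of $w$.
\item {\rm(\cite[Theorem 1]{Wu})} If $P$ is a smooth rationally connected variety over $\Omega(B)$, then $P(\Omega(B))$ is dense in $\prod_{b\in S}P(\Omega(B)_b)$ for every finite set $S\subset B$.
\end{enumerate}
\end{thm}

Part (3) is the weak approximation conjecture of Hassett and Tschinkel. It is the case of Wu's theorem in which a complex curve is viewed over $\mathbb R$; the non-proper case follows by compactifying. Wu's proof builds on \cite{DGX}. An independent proof by Starr and Tian is announced in \cite[Remark 2.3]{CaT}.

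We also use the Lang--Nishimura lemma: if a smooth $K$-variety has a rational map to $X$ and a point over a field $E\supset K$, then $X(E)\neq\emptyset$.

Let $Y\to T$ be a dominant morphism of smooth complex varieties, with $T$ projective. After compactifying $Y$ we have the \emph{relative rational quotient} $r:Y\dashrightarrow Z$, where $Z\to T$ is a morphism and $Z$ is smooth and projective \cite[IV.5]{K}. It is almost holomorphic with rationally connected general fibers. By \cite{GHS}, no rational curve in a fiber of $Z\to T$ passes through a very general point of $Z$. The fibers of $Z\to T$ may be disconnected.

\begin{lemm}\label{rigid}
Let $\gamma:\PP^1\to Y$ be a very general member of a component of the space of free curves. If $\gamma'$ is a small deformation of $\gamma$ with the same value at $0$ and the same composition with $Y\to T$, then $r\gamma'=r\gamma$.
\end{lemm}

\begin{proof}
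The map $r$ is defined along $\gamma$. Suppose that the statement fails. We get a smooth projective curve $\Gamma$ and a rational map $\Gamma\times\PP^1\dashrightarrow Z$ that contracts $\Gamma\times\{0\}$ but does not factor through $\PP^1$. By the rigidity lemma it has a point of indeterminacy on $\Gamma\times\{0\}$. Resolving it gives a rational curve through $r\gamma(0)$. This curve lies in a fiber of $Z\to T$, because the composite map to $T$ is a morphism. This is impossible, since $r\gamma(0)$ is very general.
\end{proof}

For a smooth quasi-projective variety $V$ over $\Omega$, let $\RR(V)$ be the set of $\Omega$-points of a smooth projective compactification, modulo chains of rational curves. Write $[v]$ for the class of $v\in V(\Omega)$. The next lemma is well known, cf. \cite{KS}.

\begin{lemm}\label{functor}
The set $\RR(V)$ does not depend on the compactification. It is functorial in $V$ and commutes with products. A dominant morphism with rationally connected general fiber induces a bijection.
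\end{lemm}

\begin{proof}
It suffices to prove the last assertion for smooth projective varieties. The rest follows by choosing compatible compactifications. Rational curves in the base lift, by Theorem \ref{known}(1) and (2). So we need the fibers to be rationally chain connected. This is classical for birational morphisms, and it is \cite[IV.3.5]{K} for flat ones. In general, flatten the morphism over a smooth birational model of the base, and lift the chains in the fibers of that model.
\end{proof}

The following device is due to Koll\'ar \cite{K99}.

\begin{lemm}\label{conjugate}
Let $Y$ be a smooth, quasi-projective, geometrically integral variety over a field $k$, and let $f$ be a free rational curve on $Y_{\overline k}$. For arbitrarily large $m$, there is a component $M$ of the space of free maps $\PP^1\to Y$ with two properties.
\begin{enumerate}
\item Evaluation at $0$ has geometrically irreducible generic fiber.
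\item A general member of $M$ smooths a comb with contracted handle and $m$ teeth, each a Galois conjugate of a general deformation of $f$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $E=k(Y)$. Choose a general deformation of $f$ through the generic point of $Y$. It is defined over a finite extension $E'/E$, whose degree $m$ we may enlarge. Attach it to a constant map from $\PP^1_E$ at a closed point, different from $0$, with residue field $E'$. This is a smooth $E$-point of the stack of stable maps to $\PP^1\times Y_E$ with fixed value over $0$. So it lies on exactly one geometric component, and that component is defined over $E$.
\end{proof}

From now on $X$ satisfies (L). Then $\overline X$ is Fano, hence simply connected. The spaces $U$ and $C_n$ are smooth and irreducible. The map $e_n$ is dominant for $n\gg0$ by \cite[IV.4.14]{K}. In particular $d\ge1$.

\begin{lemm}\label{addfibers}
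Let $\zeta:\PP^1\to U$ be such that $\zeta^*\ev^*T_X$ is nef and all summands of $\zeta^*T_\ev$ have degree greater than an integer $a\ge0$. Then there is $\zeta':\PP^1\to U$ on which $\ev^*T_X$ is nef, $T_\ev$ is ample, and $T_\pi$ has degree $\deg\zeta^*T_\pi+2a$.
\end{lemm}

\begin{proof}
For a globally generated bundle $E$ on $\PP^1$, the kernel of $H^0(E)\otimes\OO\to E$ is $H^0(E(-1))\otimes\OO(-1)$. On a fiber $\ell$ of $\pi$, the bundle $T_\ev$ is the quotient of this kernel for $T_X|_\ell$ by this kernel for $T_\ell$. Hence $T_\ev|_\ell=\OO(-1)^d$.

Attach $a$ fibers of $\pi$ to $\zeta$. All components of this comb are free in $U$, so it has a smoothing $\zeta'$. Twist $T_\ev$ down by two points of the handle. Its $H^1$ on the comb is $H^1(\PP^1,\zeta^*T_\ev(-a-2))=0$. By semicontinuity $T_\ev$ is ample on $\zeta'$. The other assertions are clear.
\end{proof}

Applying this with $a=1$ to a double cover, we may assume in (T) that $\deg\zeta^*T_\pi>0$.

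\section{The Geometry of Spaces of Chains}

In this section we prove Theorem \ref{geometry}(1). We work over $\C$ and fix a very twisting scroll $\zeta$ with $s=\deg\zeta^*T_\pi>0$. It is a free curve on $U$.

\begin{lemm}\label{Hrc}
For general $x$, the variety $H_x$ and the fiber $x_0^{-1}(x)\subset C_n$ are rationally connected.
\end{lemm}

\begin{proof}
Replace $\zeta$ by a very general deformation. Consider its deformations with $\zeta(0)$ and $\ev\circ\zeta$ fixed. Since $H^1(\zeta^*T_\ev(-2))=0$, their values at $\infty$ fill an open subset of a general fiber of $\ev$. By Lemma \ref{rigid}, the relative rational quotient of $\ev$ is constant on that fiber. This proves the first assertion. The variety $x_0^{-1}(x)$ is a tower of smooth fibrations whose general fibers are varieties $H_y$ or $\PP^1$. So the second assertion follows from \cite{GHS}.
\end{proof}

Put $c=\deg\zeta^*\ev^*T_X$, and fix $n_0>c$ such that $e_{n_0}$ is dominant. For $n\ge n_0$, let $r_n:C_n\dashrightarrow Z_n$ be the relative rational quotient of $e_n$. Denote the fibers of $Z_n\to X\times X$ by $Z_n(p,q)$.

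\begin{lemm}\label{dominates}
For $n\ge n_0$, every $\Delta_i$ dominates $Z_n$.
\end{lemm}

\begin{proof}
The map $\zeta$ gives a ruled surface $\PP^1\times_FU$ with a section of self-intersection $s$. Choose $n+1$ general members of the linear system of this section. They define a curve in $C_n$. The morphism $x_0$ is a tower of $2n$ smooth morphisms, whose relative tangent bundles are pulled back from $T_\ev$ and $T_\pi$. They are all ample on this curve, so the curve is free.

Let $\gamma$ be a very general deformation of it. It meets each $\Delta_i$ transversally in $s$ points. Choose $t_i\in\PP^1\setminus\{0\}$ with $\gamma(t_i)\in\Delta_i$. Let $G$ be the smooth germ of deformations of $\gamma$ that fix $\gamma(0)$ and $x_0\circ\gamma$. The $t_i$ extend to holomorphic functions on $G$.

We claim that $dt_1,\dots,dt_n$ are independent. In the step of the tower that chooses $x_i$ on $\ell_i$, the relative tangent bundle restricts to $\OO(s)$. Take a section of it that vanishes at $0$ but not at $t_i$. By ampleness it lifts through the later steps to a tangent vector of $G$. On this vector $dt_i\neq0$, while $dt_j=0$ for $j<i$. This proves the claim.

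The deformations of the free curve $x_n\circ\gamma$ with fixed value at $0$ form a smooth germ of dimension $c$. So the locus $G'\subset G$ where $x_n\circ\gamma$ is also fixed has codimension at most $c<n$. Therefore some $t_i$ is not constant on $G'$. By Lemma \ref{rigid}, $r_n\gamma'=r_n\gamma$ for $\gamma'\in G'$. Hence $r_n\gamma(t)$ lies in the closure of $r_n(\Delta_i)$ for infinitely many $t$, and so for $t=0$. Since $r_n\gamma(0)$ is very general, this $\Delta_i$ dominates $Z_n$.

Now take a very general chain in $\Delta_i$, and suppose that $i<n$. Move $\ell_i$ to $\ell_{i+1}$ along a rational curve in $H_{x_i}$. Then slide $x_i$ along $\ell_{i+1}$ to $x_{i+1}$. This is a chain of rational curves in a fiber of $e_n$, and it ends in $\Delta_{i+1}$. So $\Delta_{i+1}$ dominates $Z_n$. The same argument applies to $\Delta_{i-1}$.
\end{proof}

\begin{lemm}\label{transport}
Let $n\ge n_0$ and $m\ge1$. Let $p$ be a general point, and take a general chain of length $m$, with end points $x$ and $y$. Concatenation with this chain gives a rational map $P_n(p,x)\dashrightarrow Z_{n+m}(p,y)$ with dense image.
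\end{lemm}

\begin{proof}
Let $m=1$. Consider the map
\[
C_{n+1}\dashrightarrow Z_{n+1}\times_XU_2
\]
given by $r_{n+1}$ and the last link, where the product is taken over the last point. The target is irreducible. The diagonal $U\subset U_2$ defines a prime divisor in it.

On $\Delta_{n+1}=C_n\times_XU$ the map $r_{n+1}$ is dominant, by Lemma \ref{dominates}. It is therefore constant on the rationally connected general fibers of $\Delta_{n+1}\to C_n$. So $\Delta_{n+1}$ dominates the prime divisor. The closure of the image of $C_{n+1}$ is irreducible and strictly contains this divisor. Hence it is the whole target, which is the assertion for $m=1$.

The map for $m=1$ factors through $Z_n(p,x)$. The general case follows by composing $m$ such maps.
\end{proof}

\begin{lemm}\label{regular}
For $n>n_0$ and general $(p,q)$, the space $P_n(p,q)$ is irreducible, and its smooth compactifications have no nonzero holomorphic $1$-forms.
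\end{lemm}

\begin{proof}
Fix a general $p$. Let $g:Y\to X$ be the part of $Z_n$ over $\{p\}\times X$. The smooth projective variety $Y$ is dominated by $x_0^{-1}(p)$, so it is rationally connected. Let $X'\subset X$ be the open set over which $g$ is smooth.

Let $\ell$ be a general line and $x\in\ell$ a general point. Let $\overline P$ be a smooth compactification of $P_{n-1}(p,x)$. Lemma \ref{transport} gives a rational map $\overline P\times\ell\dashrightarrow Y\times_X\ell$ over $\ell$, with dense image in the general fiber. The groups $H^0$ and $H^1$ are birational invariants of smooth projective varieties. So for $i=0,1$, the local system $R^ig_*\Q$ embeds in a constant one over an open subset of $\ell$.

The Picard number is one, so $\ell$ meets every divisor in $X\setminus X'$, and it does so transversally at general points. Thus $R^ig_*\Q$ has trivial monodromy around all these divisors. As $X$ is simply connected, it is constant on $X'$. By the invariant cycle theorem \cite[4.1.1]{Del}, $H^i(Y,\Q)$ surjects onto $H^i(Z_n(p,q),\Q)$. Hence $Z_n(p,q)$ is connected with $b_1=0$. The lemma follows, since $r_n$ has rationally connected general fibers.
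\end{proof}

\begin{proof}[Proof of Theorem \ref{geometry}(1)]
Let $n>n_0$ and let $(p,x,y)$ be very general. Let $A$ and $A'$ be smooth projective models of $P_n(p,x)$ and $P_n(x,y)$. Put $Z=Z_{2n}(p,y)$, which is irreducible and not uniruled. Concatenation gives $\mu:A\times A'\dashrightarrow Z$. By Lemma \ref{transport} and its mirror image, $\mu$ is dominant in each variable separately.

Suppose that $z=\dim Z>0$. Fix a general $a'\in A'$ and put $f=\mu(\cdot,a')$. The map $\mu$ is defined along $A^\circ\times\{a'\}$, where $A\setminus A^\circ$ has codimension at least two. Differentiating in the second variable gives $z$ sections of $f^*T_Z$ on $A^\circ$ that generically form a basis. Their determinant vanishes on an effective divisor $E\sim-f^*K_Z$.

Let $\Gamma\subset A^\circ$ be a general complete intersection curve. Its image passes through a very general point of $Z$, so $K_Z\cdot f_*\Gamma\ge0$ by \cite{MM}. Hence $E\cdot\Gamma\le0$, and $E=0$. Thus $f^*\Omega^1_Z$ is trivial on $A^\circ$. It injects into $\Omega^1_{A^\circ}$, so $h^0(A,\Omega^1_A)\ge z$. This contradicts Lemma \ref{regular}.

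So $Z_{2n}\to X\times X$ is birational. For $m\geq n_0$, the dominant map $\Delta_{m+1}\dashrightarrow Z_{m+1}$ factors through $Z_m$. Hence $Z_m\to X\times X$ is birational for all $m\ge2n$.
\end{proof}

\section{The Second Chern Character and Twisting Scrolls}

In this section we prove Theorem \ref{geometry}(2). We work over $\C$ and assume (L) and (F). Fix a general point $x$. Put $H=H_x$ and $A=T_\pi^{-1}|_H$. By \cite{Keb}, there is a finite morphism $\tau:H\to\PP(T_xX)$ with $A=\tau^*\OO(1)$.

By \cite[Theorem 1.4]{AC}, the class $-2K_H-dA$ is ample, and one of the following holds.
\begin{enumerate}
\item[(a)] $H$ is Fano of Picard number one and is not a projective space.
\item[(b)] $H$ is rational homogeneous.
\item[(c)] $H$ is the blow-up of $\PP^d$ along a linear subspace, with exceptional divisor $E$, and $A=\OO(2)(-E)$.
\end{enumerate}

The use of Zak's theorem in the next proof follows Hwang's approach to the stability of tangent bundles \cite[\S2]{Hw}.

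\begin{lemm}\label{slope}
In cases {\rm(a)} and {\rm(b)} there is a free rational curve on $H$ whose class $\alpha$ satisfies
\[
2\,c_1(Q)\cdot\alpha>(\rk Q)\,A\cdot\alpha
\]
for every nonzero torsion free quotient $Q$ of $T_H$.
\end{lemm}

\begin{proof}
In case (b), $H$ is K\"ahler--Einstein, so $T_H$ is semistable with respect to $-K_H$. A multiple $\alpha$ of $(-K_H)^{d-1}$ is the class of a free rational curve. The inequality follows from the ampleness of $-2K_H-dA$.

Consider case (a). Since $H\ne\PP^d$, a general point lies on a rational curve of anticanonical degree at most $d$ \cite{CMSB}. This curve has $A$-degree one; in this proof we call such curves lines. So $A$ generates $\Pic(H)$, and $-K_H=iA$ with $2i>d$.

Let $h\in H$ be general. The pointed lines through $h$ form a smooth projective scheme $\KK$ of pure dimension $a=i-2$. The morphism $\tau$ is unramified at $h$ and maps lines isomorphically to projective lines. So a pointed line is determined by its tangent direction, even to first order. Thus $\KK$ is embedded in $\PP(T_hH)$. For a general member $\ell$ of a component of $\KK$, we have
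\[
T_H|_\ell=\OO(2)\oplus\OO(1)^a\oplus\OO^{d-a-1}.
\]
The affine tangent space of $\KK$ at $\ell$ is the fiber $T^+$ at $h$ of the positive part \cite[\S1]{Hw}.

We make one observation. A nonzero torsion free quotient of $T_H$ has positive degree, as one sees on a very free curve. If a general line of a covering family is tangent to a foliation, then the Bott connection shows that the normal sheaf has degree zero. Hence such a line is tangent to no foliation other than $T_H$.

Now suppose that the lemma fails for the class of a line. Let $\D\subsetneq T_H$ be the part of the Harder--Narasimhan filtration with slopes greater than $1/2$. It is nonzero because $2i>d$. Put
\[
Q=T_H/\D,\qquad s=\rk\D,\qquad c_1(Q)=cA .
\]
Then $2c\le d-s$, so $2(i-c)>s$. The slopes of $\wedge^2\D$ exceed those of $Q$, so $\D$ is a foliation.

The line $\ell$ lies in the locus where $Q$ is locally free, and it is not tangent to $\D$. So the nef bundle $Q|_\ell$ of degree $c$ has a summand of degree at least two. Its positive part has rank at most $c-1$. Hence the image of $T^+$ in $Q_h$ has dimension $u$ with $1\le u\le c-1$. Put $t=a+1-u$. Then $t\ge i-c$, so
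\[
t\le a,\qquad 2t\ge s+1 .
\]
Project $\KK$ from $\PP(\D_h)$. Let $\Phi$ be the closure of the component through $\ell$ of the fiber. It has dimension $t$, and it lies in a linear space in which $\PP(\D_h)$ is a hyperplane.

Thus every component of $\KK$ meets $\PP(\D_h)=\PP^{s-1}$ in dimension at least $(s-1)/2$. Any two components therefore meet. Since $\KK$ is smooth, it is irreducible.

The linear space $\Lambda=\PP(\D_h+T^+)$ has dimension $a+s-t$ and is tangent to $\KK$ along $\Phi$. By Zak's theorem on tangencies \cite[Chapter I]{Zak}, a linear space $\Lambda\not\supset\KK$ is tangent to $\KK$ along a set of dimension at most $\dim\Lambda-a$. Since $t>s-t$, we get $\KK\subset\Lambda$. So the linear span $W\subset T_hH$ of $\KK$ has dimension at most $a+1+s-t\le2a$. Also $W\neq T_hH$, because $u<\rk Q$.

By a theorem of Hwang and Mok \cite[\S2]{Hw}, the spans $W$ form an integrable distribution whenever $\KK$ is smooth and irreducible and $\dim W<2\dim\KK+2$. General lines are tangent to this distribution, contrary to the observation above.
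\end{proof}

The next step is the Grauert--M\"ulich argument, which was extended to families of rational curves in \cite{PRT}.

\begin{lemm}\label{GM}
There is a nonconstant map $f:\PP^1\to H$ such that all summands of $f^*T_H$ have degree greater than $\frac12\deg f^*A$.
\end{lemm}

\begin{proof}
In case (c), take a rational normal curve of degree $d$ that misses the center. Then $f^*T_H=\OO(d+1)^d$ and $\deg f^*A=2d$.

In the other cases, take $\alpha$ as in Lemma \ref{slope}. The $\alpha$-slope of every quotient $Q$ exceeds $\frac12A\cdot\alpha$ by at least $1/(2d)$. Lemma \ref{conjugate} gives a family $M$ of class $m\alpha$ with $m>2d^2$, such that $q:M\times\PP^1\to H$ has irreducible general fibers. Shrink $M$ so that $f^*T_H$ has constant splitting type $a_1\ge\dots\ge a_d$.

Let $j$ be the largest index with $a_j-a_{j+1}\ge2$, and let $j=0$ if there is none. The first $j$ summands define a subbundle $E\subset q^*T_H$. On the curves $\{f\}\times\PP^1$, the bundle $T_q$ is an extension of $T_{\PP^1}$ by a sum of copies of $\OO(-1)$. So every map $T_q\otimes E\to q^*T_H/E$ vanishes. Therefore the map to the Grassmann bundle of $T_H$ defined by $E$ is constant on the general fibers of $q$.

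We get a torsion free quotient $Q$ of $T_H$ with $f^*Q=\bigoplus_{l>j}\OO(a_l)$ for general $f$. Consecutive degrees here differ by at most one. Hence
\[
a_d\ \ge\ \frac{m\,c_1(Q)\cdot\alpha}{\rk Q}-d\ >\ \frac m2\,A\cdot\alpha. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{geometry}(2)]
Let $a=\deg f^*A$. Let $\zeta:\PP^1\to H\subset U$ be a double cover of $f$. Then $\zeta^*\ev^*T_X$ is trivial, $\deg\zeta^*T_\pi=-2a$, and all summands of $\zeta^*T_\ev$ have degree greater than $a$. Lemma \ref{addfibers} gives a very twisting scroll.
\end{proof}

\section{A Stable Relation between Sections}\label{sstable}

In this section and the next, $B$ is a smooth projective geometrically connected curve of genus $g$ over a field $k$, and $K=k(B)$. We assume (L) and (T), and that $L$ is defined over $K$.

Let $S\subset B$ be a finite set of closed points outside which $X$ has \emph{good reduction}. This means that $X$ extends to a smooth projective family on which $L$ extends to a relatively ample bundle. For each $b\in S$ we are given a \emph{nonempty} open set $\mathcal N_b\subset X(K_b)$.

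Fix $n$ such that Theorem \ref{geometry}(1) holds for $n$ and $2n$. Choose $\hat x_b\in\mathcal N_b$ so that $H_{\hat x_b}$ is projective and rationally connected, and so that $x_0^{-1}(\hat x_b)\subset C_n$ is geometrically irreducible and dominates $X$ by $x_n$. This is possible because $\mathcal N_b$ is Zariski dense.

Take a regular projective model of $X$ that extends the family over $B\setminus S$. The formal section $\hat x_b$ lies in its smooth locus. Let $t$ be a uniformizer at $b$, and let $u$ be a system of relative coordinates vanishing on $\hat x_b$. Blow up the closed point of this section $\nu$ times, and keep only the affine part of the last exceptional divisor as the fiber over $b$.

This gives a smooth quasi-projective model $\X\to B$, to which we extend $L$. Its formal sections at $b$ form the ball on which $u'=u/t^\nu$ is integral. We take $\nu$ so large that this ball lies in $\mathcal N_b$ and that Lemma \ref{local} holds.

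We now extend scalars to an algebraically closed field $\Omega$ of uncountable transcendence degree over $\overline k$. \emph{Generic} means generic over $\overline k$. At a geometric point of $S$ we write $O=\Omega[[t]]$.

\begin{defi}
A link over $\Omega((t))$ is \emph{integral} if its line has a model $\PP^1_O$ such that the rational map $\PP^1_O\dashrightarrow\X$ is regular along the closures of both marked points.
\end{defi}

\begin{lemm}\label{local}
Integrality is a $t$-adically open condition. If $\nu$ is large, there is $N$ such that any two points of $\X(O)$ that agree modulo $t^N$ are joined by a chain of $2n$ integral links.
\end{lemm}

\begin{proof}
In a projective embedding of $\X_O$, the rational map is given by binary forms over $O$ with no common zero on the generic fiber. Their ideal sheaf $I$ contains some $t^c$. A nearby link is given by forms congruent to these modulo $t^{c+1}$, and its marked points have the same reductions. By Nakayama's lemma the new forms also generate $I$. At a closed point where $I$ is invertible, the two maps are regular and take the same value. This proves openness.

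By Theorem \ref{known}(1), $H_{\hat x_b}$ has a point over $\overline k((t))$. Extend $u$ to analytic coordinates $(u,v)$ on $U$ centered at this point. Trivialize the $\PP^1$-bundle $U_2\to U$ near it, with a coordinate $z$ vanishing on the diagonal. The second point of the link $(u,v,z)$ has coordinates $u+z\theta(u,v,z)$ for a convergent series $\theta$.

Put $v=t^\nu v'$ and $z=t^{2\nu}z'$. In the coordinates $u'$ the second point is
\[
u'+t^\nu z'\,\theta(t^\nu u',t^\nu v',t^{2\nu}z').
\]
For large $\nu$ the coefficients of the second term lie in $tO$ and tend to zero. Fix integral $u'$ and $v'$. Local functions on $\X$ then pull back to rational functions of $z'$ that lie in the completed local rings of $\mathbb A^1_O$ at the closed points of the special fiber. So they lie in the local rings. Hence every link with integral parameters $(u',v',z')$ is integral.

Let $w=(v_1,z_1,\dots,v_n,z_n)$. Then $(u,w)$ are coordinates on $C_n$ near a constant chain. By the choice of $\hat x_b$, some maximal minor of $\partial x_n/\partial w$ is not identically zero at $u=0$. So the coefficient of some monomial in $w$ in this minor is a function of $u$ that does not vanish at $0$. For large $\nu$ it has constant valuation on our ball.

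After rescaling, $x_n$ is given by a series $\Phi(u',w')$ with integral coefficients tending to zero. Since $\Omega$ is infinite, the previous paragraph gives an integer $e$ with the following property. For every integral $u'$ there is an integral $w'$ at which a maximal minor of $\partial\Phi/\partial w'$ has valuation at most $e$.

Let $u''\equiv u'$ modulo $t^{2e+1}$. Hensel's lemma gives an integral $w''$ with $\Phi(u'',w'')=\Phi(u',w')$. Follow the first chain by the reverse of the second, and take $N=2e+1$.
\end{proof}

Fix $N$ that works at all points of $S$. Let $J$ be the space of sections of $\X$ over the divisor $NS$. Over $\overline k$ it is an affine space.

A section $\sigma$ is \emph{free} if $H^1(\sigma^*T_{\X/B}(-b))=0$ for all $b\in B$. The following criterion holds for any smooth family over $B$.

\begin{lemm}\label{free}
Let $b_0,\dots,b_{2g}\in B(\overline k)$ be distinct. If $(\sigma(b_j))_j$ is a generic point of $\prod\X_{b_j}$, then $\sigma$ is free.
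\end{lemm}

\begin{proof}
The $\overline k$-closure of $\sigma$ in the scheme of sections dominates the product. By generic smoothness, the global sections of $E=\sigma^*T_{\X/B}$ surject onto $\bigoplus E_{b_j}$. So $E$ has a subsheaf of full rank that is a sum of copies of $\OO(b_1+\dots+b_{2g})$. Hence $H^1(E(-b))=0$.
\end{proof}

Let $\M$ be the space of stable maps $f:C\to\X$ of the following kind. The curve $C$ is a section with lines attached in distinct fibers over $B\setminus S$, and $f^*T_{\X/B}$ is globally generated with $H^1=0$. These are close to the porcupines of \cite{dJHS}. They are unobstructed and have no automorphisms. So $\M$ is a smooth open subscheme of the Kontsevich space, with quasi-projective components. The free sections are dense in it, and the maps with one line form a divisor.

The determinant of the direct image of $f^*L$ on $B$ defines the \emph{Abel map} $\alpha:\M\to\Pic_B$, see \cite{dJHS}. It sends a section $\sigma$ with lines attached over a divisor $D$ to $\sigma^*L(D)$.

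For a component $\Sigma$ of $\M$, let $\Comb_m(\Sigma)$ parametrize members of $\Sigma$ with $m$ further free lines attached in new fibers. It is smooth and irreducible. The general fiber of
\[
\Comb_m(\Sigma)\to\Sigma\times\Sym^mB
\]
is a product of varieties $H_x$. The variety $\Comb_m(\Sigma)$ maps into one component of $\M$, which we denote by $\Sigma[m]$. Lemma \ref{functor} now gives a map
\[
\RR(\Sigma)\times\RR(\Sym^mB)\to\RR(\Sigma[m]),\qquad(\xi,[D])\mapsto\xi+D .
\]
The class $\xi+D$ depends only on $\xi$ and on the linear equivalence class of the effective divisor $D$. The map $\alpha$ is constant on rational curves, and $\alpha(\xi+D)=\alpha(\xi)(D)$. Applying functoriality to the variety of combs with two groups of extra lines, we get
\[
(\xi+D)+D'=\xi+(D+D').
\]

The relative space of chains of length $2n$ over $B\setminus S$ has a dense open subset $\mathcal C$ that is smooth over $\X\times_B\X$. Fix a finite Galois stable set $T\subset B(\overline k)$ of at least $2g+1$ points in the image of $\mathcal C$.

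We call a component of $\M$ \emph{large} if its sections dominate $J\times\prod_{b\in T}\X_b$. By Theorem \ref{known}(3), some section maps to a generic point of this product. It is free by Lemma \ref{free}, so large components exist. If $\Sigma$ is large, then so are its Galois conjugates and all $\Sigma[m]$.

\begin{prop}\label{stable}
Let $\sigma$ and $\tau$ be generic points of large components $\Sigma$ and $\Sigma'$. Suppose that they have the same image $j\in J$ and are independent over $\overline k(j)$. Then
\[
[\sigma]+D=[\tau]+D'
\]
for some effective divisors $D$ and $D'$. In particular, any two large components satisfy $\Sigma[m]=\Sigma'[m']$ for some $m$ and $m'$.
\end{prop}

\begin{proof}
The tuple $(\sigma(b),\tau(b))_{b\in T}$ is generic. So the point $(\sigma,\tau)$ of $X\times X$ over $\Omega(B)$ lies in every dense open subset defined over $\overline k(B)$. By Theorem \ref{geometry}(1), $P=P_{2n}(\sigma,\tau)$ is a smooth rationally connected variety over $\Omega(B)$.

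At each point of $S$, Lemma \ref{local} gives a nonempty open set of local points of $P$ whose links are all integral. Choose a generic point of a component of $\prod_{b\in T}\mathcal C_b$ over $(\sigma(b),\tau(b))_{b\in T}$. By smoothness it lifts to local points of $P$ at $T$. Theorem \ref{known}(3) gives a point of $P(\Omega(B))$ approximating all these data.

The vertices of this chain are sections $\sigma=\sigma_0,\sigma_1,\dots,\sigma_{2n}=\tau$ of $\X$. Each takes generic values on $T$, so each is free by Lemma \ref{free}.

Lines cannot break over $B\setminus S$, and the links are integral at $S$. So the $i$-th link extends to a $\PP^1$-bundle $\varpi:R_i\to B$ with two sections and a rational map to $\X$. This map is regular over $B\setminus S$ and along the two sections, which it takes to $\sigma_{i-1}$ and $\sigma_i$.

There are reduced divisors $D_i$ and $D_i'$ on $B\setminus S$, over which the lines are free, such that
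\[
\sigma_{i-1}+\varpi^*D_i\sim\sigma_i+\varpi^*D_i'\quad\text{on }R_i .
\]
The pencil spanned by these two curves defines a rational map $\PP^1\dashrightarrow\M$ that is regular at both of them. Hence $[\sigma_{i-1}]+D_i=[\sigma_i]+D'_i$. Take $D=\sum D_i$ and $D'=\sum D_i'$.
\end{proof}

\section{The Abel Map}

We keep the notation of Section \ref{sstable}. The aim of this section is the following result.

\begin{thm}\label{abel}
For every $e\gg0$, there is a geometrically irreducible component $\Sigma_e$ of $\M$, defined over $k$, such that $\alpha:\Sigma_e\to\Pic^e_B$ is dominant with rationally connected general fiber.
\end{thm}

Fix a large component $\Sigma$.

\begin{lemm}\label{ruled}
Let $m\gg0$, and let $\rho\cup\ell$ be a general member of $\Comb_1(\Sigma[m])$. There is a $\PP^1$-bundle $R\to B$ with a rational map to $\X$ over $B$ with the following property. The comb lifts to the union of a fiber and a section of self-intersection at least $4g$, and the map is regular along this union.
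\end{lemm}

\begin{proof}
\emph{Step 1: twisting teeth.}
Apply Lemma \ref{conjugate} to $U$ over $\overline k(B)$ and to a very twisting scroll with $\deg\zeta^*T_\pi>0$. Spread the resulting family $M$ out over an open subset of $B$. On its general member $\zeta$, the bundles $T_\ev$ and $\ev^*T_{\X/B}$ are nef and $T_\pi$ has positive degree. The $L$-degree $h$ of $\ev\circ\zeta$ is positive. Otherwise $L$ would have square $-\deg\zeta^*T_\pi<0$ on the scroll.

Let $\Sigma'$ be any component of $\M$. Attach a curve $\ev\circ\zeta$ to a section in $\Sigma'$. By Lemma \ref{conjugate}(1), these unobstructed stable maps form an irreducible family. So their smoothings lie in a single component $\Sigma'\langle1\rangle$, which is large if $\Sigma'$ is. The operations $[1]$ and $\langle1\rangle$ commute, because a section with one tooth of each kind is unobstructed and its nodes can be smoothed in either order.

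By Proposition \ref{stable} and a comparison of degrees, $\Sigma\langle1\rangle[a]=\Sigma[a+h]$ for some $a$. Write $\langle l\rangle$ for the $l$-th iterate. Then
\begin{equation}\label{components}
\Sigma[a+j]\langle l\rangle=\Sigma[a+j+lh]\qquad(j,l\ge0).
\end{equation}
So it suffices to prove the lemma for $\Sigma'\langle l\rangle$ with $l\gg0$, for each of the components $\Sigma'=\Sigma[a+j]$ with $0\le j<h$.

\emph{Step 2: extending the family of lines.}
Let $\mathcal U$ be the space of pointed free lines in the fibers over $B\setminus S$. Embed it as a dense open subset of a smooth variety $\overline\Y$ that is projective over $\X$. Over $\mathcal U$ we have a $\PP^1$-bundle with a section and a map to $\X$.

Let $\epsilon$ be a uniformizer at the generic point of a divisor in $\overline\Y\setminus\mathcal U$. Let $z$ be a coordinate on the generic line that vanishes on the section. Local coordinates of $\X$ pull back to rational functions of $z$ whose values at $z=0$ are regular along this divisor. Substitute $z=\epsilon^cz'$ with $c\gg0$. These functions then become regular where $z'=\epsilon=0$.

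Thus the bundle and its section extend over an open set $\Y\supset\mathcal U$ whose complement has codimension at least two, so that the map to $\X$ is regular along the section. The normal bundle $\mathcal T$ of the section extends $T_\pi$. A section $\tilde\rho$ of $\Y\to B$ therefore gives a ruled surface $R$, containing its image $\rho$ as a section of self-intersection $\deg\tilde\rho^*\mathcal T$.

\emph{Step 3: lifting a section.}
Let $\sigma\in\Sigma'$ be general. The evaluation map of the family of free sections is smooth. By generic smoothness, $\overline\Y_\sigma=\overline\Y\times_{\X}B$ is smooth of dimension $d+1$, and the part of it outside $\Y$ has codimension at least two.

The generic fiber of $\overline\Y_\sigma\to B$ is rationally connected, and all sections lie in the smooth locus of this map. By Theorem \ref{known}(3) and Lemma \ref{free}, there is a free section. A general deformation $\tilde\sigma$ of it lies in $\Y$ and passes through a general point of $\mathcal U$. The morphism $\Y\to\X$ is smooth along $\tilde\sigma$, and $H^1(\tilde\sigma^*T_{\Y/\X}(-b))=0$ for all $b$.

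Attach $l$ general members of $M$ to $\tilde\sigma$ at general points. On this comb, $T_{\Y/B}$ and $T_{\Y/\X}(-b)$ have vanishing $H^1$ for general $b$. So it smooths to a section $\tilde\rho$ with $H^1(\tilde\rho^*T_{\Y/\X}(-b))=0$, whose image $\rho$ lies in $\Sigma'\langle l\rangle$. For $l\gg0$ we have $\deg\tilde\rho^*\mathcal T\ge4g$.

By the vanishing of $H^1$, every small deformation of $\rho$, of $b$ and of the pointed line $\tilde\rho(b)$ comes from a deformation of $\tilde\rho$. This proves the lemma.
\end{proof}

Let $Z_m$ now denote a smooth projective model of the maximal rationally connected quotient of $\Sigma[m]$. It is not uniruled \cite{GHS}.

\begin{lemm}\label{boundary}
For $m\gg0$, attaching a line induces a dominant rational map $Z_m\times B\dashrightarrow Z_{m+1}$.
\end{lemm}

\begin{proof}
Take $\rho\cup\ell\subset R$ as in Lemma \ref{ruled}, with $\ell$ over $b$. Let $E$ be the direct image of $\OO_R(\rho)$ on $B$. It has rank two and degree at least $4g$. The bundle $E^\vee\otimes\omega_B$ has negative degree, so its global sections do not generate it at $b$. By Serre duality, $h^0(E(b))>h^0(E)$. By Riemann--Roch, $h^0(E(b))\ge4>h^0(\OO_B(b))$.

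So some member of $|\rho+\ell|$ contains neither $\ell$ nor $\rho$. Together with $\rho+\ell$ it spans a pencil. This pencil corresponds to two generically independent sections of $E(b)$ with no common zero. Hence its general member is a section of $R$.

Thus a general point of the prime divisor $\Comb_1(\Sigma[m])$ in $\Sigma[m+1]$ lies on a rational curve that is not contained in the divisor. These curves sweep out a dense subset of $\Sigma[m+1]$. So the divisor dominates $Z_{m+1}$. The map from the divisor to $Z_m\times B$ has rationally connected general fibers, and they are contracted in $Z_{m+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abel}]
The component $\Sigma$ has finitely many Galois conjugates $\Sigma'$. They are large and have the same degree. By Proposition \ref{stable}, $\Sigma'[m]=\Sigma[m]$ for $m\gg0$. So $\Sigma[m]$ is defined over $k$ for $m\gg0$. We show that it is the required component, with $e=\deg\Sigma+m$.

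Replace $\Sigma$ by some $\Sigma[m_0]$, so that Lemma \ref{boundary} holds for all $m\ge0$. By composition we get a dominant map
\[
\phi:\Sigma\times B^m\dashrightarrow Z_m .
\]
For generic $(\sigma,D)$, the class of $\phi(\sigma,D)$ in $\RR(Z_m)$ is the image of $[\sigma]+D$. A generic point of $Z_m$ is alone in its class. So $[\sigma]+D$ determines $\phi(\sigma,D)$.

The pairs $(\sigma,\tau)$ in Proposition \ref{stable} with $\Sigma'=\Sigma$ are generic points of finitely many varieties. They form finitely many orbits under $\mathrm{Aut}(\Omega/\overline k)$. So there is $c$ such that every such pair satisfies
\[
[\sigma]+D_0=[\tau]+D_0'\quad\text{with}\quad\deg D_0=\deg D_0'\le c .
\]
Let $m\ge c+g$, and consider the dominant map
\[
\beta:\Sigma\times B^m\dashrightarrow J\times\Pic^e_B,\qquad(\sigma,D)\mapsto(\sigma|_{NS},\,\sigma^*L(D)).
\]
Let $(\sigma,D)$ and $(\tau,D')$ be generic points with the same image under $\beta$, independent over that image. Then $(\sigma,\tau)$ is a pair as above. By Riemann--Roch, $D\sim D_0+E$ with $E$ effective. We have $\sigma^*L(D)\cong\tau^*L(D')$ and $\sigma^*L(D_0)\cong\tau^*L(D_0')$, so $D'\sim D_0'+E$. Therefore $[\sigma]+D=[\tau]+D'$, and $\phi$ takes the same value at the two points.

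It follows that $\phi$ factors through a dominant map $J\times\Pic^e_B\dashrightarrow Z_m$. Since $J$ is an affine space and $Z_m$ is not uniruled, it factors through a dominant map $\Pic^e_B\dashrightarrow Z_m$. The Abel map induces $Z_m\dashrightarrow\Pic_B^e$, and the composition is the identity of $\Pic^e_B$. So both maps are birational, which proves the theorem.
\end{proof}

\section{The Main Theorem}

By Theorem \ref{geometry}(2), we may assume (L) and (T). We first treat the case where local points exist.

\begin{prop}\label{hasse}
Theorem \ref{anyfield} holds if $X$ has good reduction outside a finite set $S$ and $X(K_b)\ne\emptyset$ for all $b\in S$.
\end{prop}

\begin{proof}
Choose $e\gg0$ such that $B$ has a divisor of degree $e$ over $k$. Let $W$ be a smooth projective model of the component $\Sigma_e$ of Theorem \ref{abel}. The Abel map extends to $W$. By Theorem \ref{known}(2), its fiber over a $k$-point of $\Pic_B^e$ contains a rationally connected $k$-variety $V$. The universal section gives a rational map $W_K\dashrightarrow X$, and $W_K$ has a $K(V)$-point. We conclude by the Lang--Nishimura lemma.
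\end{proof}

To remove the local hypothesis, we use a pencil of covers of $B$ in which one member has a copy of $B$ as a component. Degenerations of this kind are used in \cite{GHS,dJS03}. Here the pencil is chosen so that its generic member has the local points that we need.

\begin{proof}[Proof of Theorem \ref{anyfield}]
Let $X$ have good reduction outside the finite set $S$. Choose a closed point of $X$, with residue field $K[z]/(p)$ for a monic irreducible polynomial $p$. We may assume that $\deg p\ge2$, so $p(0)\neq0$.

Let $b\in S$, and let $(E,v)$ be a complete valued extension of $K_b$. Suppose that $z,\epsilon\in E$ satisfy $p(z)=\epsilon z$ with $v(\epsilon)$ large. Then $v(z)$ is bounded below, so $v(p(z))$ is large. Since $p$ and $p'$ are coprime, $v(p'(z))$ is bounded above. By Hensel's lemma $p$ has a root in $E$, and so $X(E)\ne\emptyset$. This holds as soon as $v(\epsilon)\ge N_b$, where $N_b$ depends only on $p$ and $b$. Choose $w\in K^*$ vanishing to order at least $N_b$ at each $b\in S$.

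Now let $z$ be an indeterminate, and put
\[
K_1=K(z),\qquad\lambda=\frac{wz}{p(z)} .
\]
Let $k_1$ be the algebraic closure of $k(\lambda)$ in $K_1$. Then $K_1$ is the function field of a geometrically connected curve over $k_1$.

Let $v$ be a place of $K_1/k_1$. If $v$ is trivial on $K$, or lies over a point outside $S$, then $X_{K_1}$ has good reduction at $v$. If $v$ lies over a point of $S$, then $v(\lambda)=0$ and $p(z)=(w/\lambda)z$. So $X$ has a point in the completion at $v$. By Proposition \ref{hasse}, there is a rationally connected $k_1$-variety $V_1$ with $X(K_1(V_1))\ne\emptyset$.

It remains to specialize to $z=0$. Let $\Gamma$ be the smooth projective $k$-curve with function field $k_1$. The function $\lambda$ vanishes to order one along $B\times\{0\}\subset B\times\mathbb A^1$. So the rational map $B\times\mathbb A^1\dashrightarrow\Gamma$ is a smooth morphism on an open set $Y$ meeting $B\times\{0\}$, and it contracts this curve to a closed point $o$. The residue field of $o$ embeds in $K$, so it is $k$.

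Let $W$ be a smooth projective $k$-variety with a morphism to $\Gamma$ whose generic fiber is birational to $V_1$. By Theorem \ref{known}(2), the fiber over $o$ contains a rationally connected $k$-variety $V$.

The variety $Y\times_\Gamma W$ is smooth over $W$, and its function field is $K_1(V_1)$. Its generic fiber over $B$ is thus a smooth $K$-variety with a rational map to $X$. It contains the generic point of $B\times\{0\}\times V$, whose residue field is $K(V)$. By the Lang--Nishimura lemma, $X(K(V))\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{global}]
We argue as in \cite{SX}. By Theorem \ref{anyfield}, a smooth projective rationally connected $k$-variety $V$ maps to the Hilbert scheme of $\X_k$, with its generic point going to a section. Choose a flat projective model of $V$ over the ring of integers that maps to the relative Hilbert scheme of $\X$. Every such model of a smooth projective rationally connected variety has an $\mathbb F$-point \cite{EX}. This point gives a curve in $\X_{\mathbb F}$ of degree one over $\mathcal B_{\mathbb F}$. Its horizontal component is a section.
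\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $X(K)\ne\emptyset$, then the Galois invariant class $L$ descends to $K$. Conversely, suppose that $L$ is defined over $K$.

Choose a smooth projective surface $Y$ with function field $K$ on which the given valuations correspond to curves. Take a general Lefschetz pencil of very ample curves on $Y$ with at least two base points. Then $K=k(B)$ with $k=\C(t)$. The curve $B$ has a $k$-point, and the given valuations are closed points of $B$.

The variety $V$ of Theorem \ref{anyfield} has a smooth projective model, which has a $k$-point by Theorem \ref{known}(1). The Lang--Nishimura lemma gives $X(K)\neq\emptyset$. This proves (1).

For (2), we first check that $\Pic^0_B(k)$ is Zariski dense. Its closure contains the image $A$ of $\Pic^0(Y)_k$. The monodromy representation on the vanishing cohomology is irreducible, so $\Pic^0_B/A$ is zero or simple over $k$.

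Suppose that it is not zero. The vanishing cycles are conjugate, so none of them is homologous to zero. Hence all members of the pencil are irreducible. Let $E_1$ and $E_2$ be the exceptional curves over two base points. If a nonzero multiple of $E_1-E_2$ restricted to a point of $A(k)$, it would be numerically proportional to a fiber. This is impossible, since $(E_1-E_2)^2=-2$. So $\Pic^0_B(k)$ has infinite image in $\Pic^0_B/A$, and it is dense. As $B(k)\ne\emptyset$, every $\Pic^e_B(k)$ is dense too.

Now let $S$ contain the given valuations and the places of bad reduction. At the given valuations choose arbitrary nonempty open sets $\mathcal N_b\subset X(K_b)$. At the other points of $S$ take $\mathcal N_b=X(K_b)$, which is nonempty by (1).

By Theorem \ref{abel}, the fiber of $\Sigma_e\to\Pic^e_B$ over a general $k$-point is smooth and rationally connected, and sections are dense in it. Its $k$-points are Zariski dense by Theorem \ref{known}(1) and (3). So one of them is a section of $\X\to B$. It gives a point of $X(K)$ that lies in every $\mathcal N_b$. This proves (2).
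\end{proof}

\end{document}
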